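\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{{\rm dist}}
\renewcommand{\div}{{\rm div}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Solitary waves and vortex rings for the Schr\"odinger map equation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of smooth, exponentially localized solitary waves for the Schr\"odinger map equation from $\R^3$ to $\S^2$. Such waves were observed numerically by Cooper. For every speed $c>0$ and every frequency $c^2/4<\omega<c^2/2$, we obtain a wave of least action through a constrained minimization in which no symmetry is imposed. A reflection argument makes the limit of a minimizing sequence axisymmetric, and its smoothness is deduced from this symmetry. We also construct arbitrarily thin vortex rings, and show that they are stable under axisymmetric perturbations.
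\end{abstract}

\section{Introduction}

\subsection{Statement of the results}

This paper is concerned with solitary waves for the Schr\"odinger map equation
\begin{equation}
\label{SM}\tag{SM}
\partial_t u=u\times\Delta u,\qquad u:\R^3\times\R\to\S^2 .
\end{equation}
This is the Landau-Lifshitz equation of an isotropic ferromagnet. We write $x=(x_1,x_\perp)\in\R\times\R^2$ and $r=|x_\perp|$. We let $e=(0,0,1)$ be the north pole of $\S^2$, and $\mathcal R_\theta$ the rotation of angle $\theta$ about $e$. A solitary wave of speed $c>0$ and frequency $\omega$ is a solution
$$u(x,t)=\mathcal R_{\omega t}\,m(x_1-ct,x_\perp),$$
whose profile $m$ tends to $e$ at infinity. The profile then solves
\begin{equation}
\label{TW}\tag{TW}
c\,\partial_1m+m\times(\Delta m+\omega e)=0 .
\end{equation}
Near $e$, this equation has small solutions oscillating like $\exp(ikx_1)$ when $k^2-ck+\omega=0$. Localized waves should therefore be looked for in the range $\omega>c^2/4$.

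We work in the class
$$\X=\big\{m:\R^3\to\S^2\ \text{locally Lipschitz},\ m-e\in H^1(\R^3),\ m(x)\to e\ \text{as}\ |x|\to\infty\big\},$$
and we set $\eta=1-m_3=\frac12|m-e|^2$ throughout. Three conserved quantities of \eqref{SM} play a role. The first two are the energy and the number of spin reversals,
$$E(m)=E_1(m)+E_\perp(m)=\frac12\int_{\R^3}|\partial_1m|^2+\frac12\int_{\R^3}|\nabla_\perp m|^2,\qquad N(m)=\int_{\R^3}\eta .$$
The third one is the momentum (see \cite{PT}). For $m\in\X$, there is a unique function $w\in L^1(\R^2)$ such that
\begin{equation}
\label{defw}
\partial_jw(x_\perp)=\int_\R\det(m,\partial_jm,\partial_1m)\,dx_1,\qquad j=2,3
\end{equation}
(see Subsection \ref{subdef}). It measures the algebraic area enclosed on $\S^2$ by the loop $m(\cdot,x_\perp)$. The momentum is
$$P(m)=\int_{\R^2}w,$$
and \eqref{TW} is the Euler-Lagrange equation of the action
$$S=E+\omega N-cP=E_\perp+B,\qquad\text{where}\quad B=E_1+\omega N-cP .$$

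In dimension one, the solitary waves are explicit \cite{TjW}. Cooper computed solitary waves in dimension two \cite{Co1}, and then in dimension three \cite{Co2}, by extremizing $E$ numerically for given $N$ and $P$. In dimension three he found magnetic analogues of the vortex rings of fluid mechanics. Related computations for anisotropic ferromagnets are in \cite{IS,Su}.

On the rigorous side, planar solitary waves with energy less than $4\pi$ were recently constructed by Wei \cite{We} and by Chung and Han \cite{CH}. The results we know of in dimension three concern a different equation, with an easy-plane anisotropy. For that equation, Lin and Wei \cite{LW} built smooth travelling waves of small speed. Juneman, Li and Wei \cite{JLW} reached every subsonic speed, with solutions in the sense of distributions, whose smoothness they obtain in dimension two. To our knowledge, the existence of a finite energy solitary wave for \eqref{SM} on $\R^3$ has remained open.

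There are two obstacles. First, the energy is supercritical in dimension three, and a weak solution of finite energy may be very singular. Already harmonic maps into $\S^2$ can be discontinuous everywhere \cite{Ri}. Second, the momentum is not weakly continuous. Indeed, consider a map which covers $\S^2$ once in each cross-section of a thin tube around a circle of radius $R$. As the tube shrinks, one may have
\begin{equation}
\label{singular}
E\to8\pi^2R,\qquad P\to4\pi^2R^2,\qquad N\to0,
\end{equation}
while the map converges weakly to $e$. The action of this singular ring is stationary for $R=1/c$, where it is equal to $4\pi^2/c$.

Every solution in $\X$ satisfies $B(m)=0$ (see Lemma \ref{poho}). This leads to the minimization problem
\begin{equation}
\label{defsigma}
\sigma(c,\omega)=\inf\big\{E_\perp(m),\ m\in\X\setminus\{e\},\ B(m)\le0\big\}.
\end{equation}
We say that a map is axisymmetric if it depends only on $(x_1,r)$. Our main result is the following.

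\begin{theorem}
\label{main}
Let $c>0$ and
$$\frac{c^2}4<\omega<\frac{c^2}2 .$$
Then \eqref{TW} has a non-constant solution $m\in\X$, which is real-analytic and axisymmetric, and such that $m-e$ decays exponentially. It achieves the infimum \eqref{defsigma}, and
$$0<S(m)=\sigma(c,\omega)<\frac{4\pi^2}c .$$
The action of any non-constant solution to \eqref{TW} in $\X$ is at least $S(m)$.
\end{theorem}

\begin{remark}
The lower bound on $\omega$ cannot be improved in \eqref{defsigma}: for $\omega<c^2/4$, wave packets of small amplitude show that $\sigma(c,\omega)=0$. The upper bound $c^2/2$ is the frequency below which the singular ring lowers its action by opening a core. We do not know whether it is optimal.
\end{remark}

\begin{theorem}
\label{symmetry}
Let $c$ and $\omega$ be as in Theorem \ref{main}. Every minimizer for \eqref{defsigma} is a solution to \eqref{TW} up to a dilation of $x_\perp$, and is axisymmetric up to a translation.
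\end{theorem}

We next turn to vortex rings. By scaling, we may look for rings of radius one. In view of \eqref{singular}, we set, for $\nu>0$,
\begin{equation}
\label{defI}
I(\nu)=\inf\Big\{E(m)+\frac38N(m),\ m\in\X\ \text{axisymmetric},\ P(m)=4\pi^2,\ N(m)\le\nu\Big\},
\end{equation}
and we denote by $\M_\nu$ the set of minimizers. The coefficient $\frac38$ could be replaced by any number in $(\frac14,\frac12)$. An element of $\M_\nu$ has least energy among the axisymmetric maps with the same $N$ and $P$, as in Cooper's variational problem.

\begin{theorem}
\label{rings}
There exists $\nu_0>0$ such that the following holds for $0<\nu\le\nu_0$.\\
i) The set $\M_\nu$ is not empty. Its elements are real-analytic, exponentially localized solutions to \eqref{TW}, for some $c>0$ and $\omega\ge\frac38$. Minimizing sequences for \eqref{defI} are relatively compact in $e+H^1(\R^3)$, up to translations in $x_1$.\\
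ii) For every $\eps>0$, there is $\delta>0$ such that any axisymmetric solution $u\in C([0,T),e+H^3(\R^3))$ to \eqref{SM} with $\dist_{H^1}(u(0),\M_\nu)\le\delta$ satisfies $\dist_{H^1}(u(t),\M_\nu)\le\eps$ on $[0,T)$.\\
iii) Let $\nu_n\to0$ and $m_n\in\M_{\nu_n}$. Then the speed of $m_n$ tends to $1$ and, up to translations in $x_1$,
$$\frac12|\nabla m_n|^2\,dx\rightharpoonup4\pi\,\mathcal H^1\llcorner\{x_1=0,\ r=1\}.$$
Moreover, there are harmonic maps $Q_n:\R^2\to\S^2$ of degree one such that
$$\int_{\R\times(\frac12,\frac32)}|\nabla(m_n-Q_n)|^2\,dx_1\,dr\to0 .$$
\end{theorem}

\begin{remark}
Theorem \ref{rings} is a counterpart of the vortex rings built in \cite{BOS} for the Gross-Pitaevskii equation. Unlike in Theorem \ref{main}, minimality and stability are proved only among axisymmetric maps. The twisted rings of \cite{Co2}, which have a non-zero Hopf invariant, are not considered here.
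\end{remark}

\subsection{Some elements in the proofs}

If $m$ solves \eqref{TW}, then $m(\lambda\,\cdot)$ solves it with parameters $(\lambda c,\lambda^2\omega)$. Hence we take $c=1$ when we discuss \eqref{defsigma}, and we write $\sigma=\sigma(1,\omega)$. The constraint in \eqref{defsigma} goes back to Brezis and Lieb \cite{BL}, and was used by Mari\c{s} \cite{Ma2} for travelling waves. As in \cite{BC,BN}, the first task is to compare the infimum with the level at which compactness is lost.

\begin{prop}
\label{level}
If $\frac14<\omega<\frac12$, then $0<\sigma<4\pi^2$. Moreover $I(\nu)<8\pi^2$ for every $\nu>0$.
\end{prop}

Combined with an isoperimetric estimate for $P$, this shows that minimizing sequences have non-constant weak limits. These are \emph{weak solutions}, that is maps $m\in e+H^1(\R^3)$ with values in $\S^2$ such that
$$\div(m\times\nabla m)+\omega\,m\times e+c\,\partial_1m=0$$
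in the sense of distributions.

The main difficulty is to obtain a smooth limit. For this we use the reflection argument of B\'ethuel, Gravejat and Saut \cite{BGS}. Given a half-plane $H\subset\R^2$ and $m\in\X$, let $m^H$ be the map which is equal to $m$ on $\R\times H$, and is even with respect to $\R\times\partial H$. If $H'$ is the complementary half-plane, then
\begin{equation}
\label{double}
F(m^H)+F(m^{H'})=2F(m)\qquad\text{for}\ F=E_1,\ E_\perp,\ N,\ P .
\end{equation}
In \cite{BGS}, the analogous identity for the Gross-Pitaevskii equation shows that the least energy is a concave function of the momentum, and this leads to compactness. Following Lopes \cite{Lo}, it also gives the symmetry of the minimizers, which are known beforehand to be analytic.

Here the order has to be reversed, since nothing is known about the regularity of the limit. We apply \eqref{double} to the minimizing sequence itself, and we compare the equations satisfied by the weak limits of all its reflections. This is close in spirit to \cite{Ma1}, where $C^1$ minimizers are treated.

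\begin{prop}
\label{weaksol}
Let $c=1$ and $\frac14<\omega<\frac12$. There exists a non-constant axisymmetric weak solution $m$ such that $E_\perp(m)\le\sigma$.
\end{prop}

Away from the axis, the problem is then two-dimensional, and $m$ is smooth. On the axis we use minimality, in a form which applies to both \eqref{defsigma} and \eqref{defI}. Let $(m_n)$ be a sequence of axisymmetric maps in $\X$, bounded in $e+H^1$. We say that it is \emph{almost minimizing for $(c,\omega)$} if there are $d_0>0$, $K$ and $\eps_n\to0$ with the following property. Let $m'\in\X$ be axisymmetric, and let $a,b\in\R$ satisfy
$$E_1(m')\le E_1(m_n)+a,\qquad E_\perp(m')\le E_\perp(m_n)+b .$$
Set $\delta N=N(m')-N(m_n)$, $\delta P=P(m')-P(m_n)$ and $d=|a|+|b|+|\delta N|+|\delta P|$. If $d\le d_0$, then
\begin{equation}
\label{almost}
a+b+\omega\,\delta N-c\,\delta P\ge-Kd^2-\eps_n .
\end{equation}

\begin{prop}
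\label{smooth}
Let $\omega>c^2/4$, and let $m$ be the weak limit of an almost minimizing sequence for $(c,\omega)$. Then $m$ belongs to $\X$, it is a real-analytic solution to \eqref{TW}, and $m-e$ decays exponentially.
\end{prop}

The proof rests on the fact that an axisymmetric map sends a sphere centered on the axis into a curve. It can therefore be extended to the ball as efficiently as a scalar function, and no smallness of the energy is required.

\subsection{Outline of the paper}

Section \ref{secP} is devoted to the momentum. Section \ref{secsol} deals with finite energy solutions, and contains the proof of Proposition \ref{smooth}. In Section \ref{secmin}, we study the minimization problem \eqref{defsigma} and prove Propositions \ref{level} and \ref{weaksol}. The three theorems are proved in Section \ref{secproofs}.

\section{Properties of the momentum}
\label{secP}

The letter $K$ denotes constants which may change from line to line, and $E(m,U)$ is the energy of $m$ in a set $U$. The \emph{dilation of parameters $(\lambda,\tau)$} replaces $m$ by $m(x_1/\lambda,x_\perp/\sqrt\tau)$. Its effect is
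\begin{equation}
\label{dilation}
(E_1,E_\perp,N,P)\longmapsto\Big(\frac\tau\lambda E_1,\ \lambda E_\perp,\ \lambda\tau N,\ \tau P\Big).
\end{equation}

\subsection{Definition of the momentum}
\label{subdef}

Let $\varphi$ be the longitude on $\S^2$. The form $\alpha=\eta\,d\varphi$ is smooth away from the south pole, $d\alpha$ is the area form, and $|\alpha|^2=\eta/(2-\eta)$. Given $0<\delta\le\frac14$, we choose a smooth function $h$ on $[0,2]$ such that
$$h(t)=t\ \text{for}\ t\le\frac{\delta^2}4,\qquad h(t)=0\ \text{for}\ t\ge\delta,\qquad0\le h(t)\le t,\qquad-\delta\le h'\le1 .$$
Then $\alpha_\delta=h(\eta)\,d\varphi$ is smooth on $\S^2$, and the area form is the sum of $d\alpha_\delta$ and $(1-h'(\eta))\,d\alpha$.

Let $m\in\X$, and set $U=\{x\in\R^3,\ \eta(x)>\delta^2/4\}$, which is a bounded set. The function
$$w_0(x_\perp)=\int_\R\alpha_\delta(\partial_1m)\,dx_1$$
is integrable, and it satisfies \eqref{defw} with an additional factor $h'(\eta)$ in the integrand. The pull-back of $(1-h'(\eta))\,d\alpha$ is a bounded closed form, supported in $\overline U$. Hence there is a compactly supported Lipschitz function $w_1$ on $\R^2$ such that
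$$\partial_jw_1=\int_\R(1-h'(\eta))\det(m,\partial_jm,\partial_1m)\,dx_1,\qquad j=2,3.$$
The sum $w=w_0+w_1$ is an integrable solution to \eqref{defw}. It is the only one, so that it does not depend on $h$.

This construction shows that $w$ is local in the following sense. If two maps of $\X$ coincide on $\R\times O$, where $O$ is open, connected and unbounded, then their functions $w$ coincide on $O$. Identity \eqref{double} follows. So does the estimate
\begin{equation}
\label{localP}
|P(m')-P(m)|\le\frac\rho2\big(E(m,\mathcal B)+E(m',\mathcal B)\big),
\end{equation}
when $m'=m$ outside a ball $\mathcal B$ of radius $\rho$ centered on the axis. Indeed, $w'-w$ is then supported in $\{r\le\rho\}$, and $\int(w'-w)=-\frac12\int x_\perp\cdot\nabla(w'-w)$.

\subsection{An isoperimetric estimate}

\begin{lemma}
\label{iso}
Let $m\in\X$ and $0<\delta\le\frac14$. Set $E_1^+=\frac12\int_U|\partial_1m|^2$ and $E_1^-=E_1-E_1^+$. Then
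\begin{equation}
\label{iso0}
\int_{\R^2}|w|\le(1+K\delta)\Big(\sqrt{E_1^-N}+\frac{E_1^+E_\perp}{4\pi^2}\Big)+K_\delta\sqrt{E_1|U|},
\end{equation}
where $K$ is universal and $K_\delta$ depends only on $\delta$. Moreover,
\begin{equation}
\label{isodist}
\int_{\R^2}\dist(w,4\pi\Z)\le K\sqrt{E_1N}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell(x_\perp)=\int_\R1_U|\partial_1m|\,dx_1$, so that $\int\ell\le\sqrt{2E_1|U|}$. Since $|\alpha_\delta|\le\min\{|\alpha|,1\}$, the Cauchy-Schwarz inequality gives
\begin{equation}
\label{estw0}
\int_{\R^2}|w_0|\le(1+\delta)\sqrt{E_1^-N}+\int_{\R^2}\ell .
\end{equation}
We next claim that, almost everywhere,
\begin{equation}
\label{estw1}
\dist(w_1,4\pi\Z)\le4\pi\ell .
\end{equation}
This is clear if $\ell\ge\frac12$. Otherwise the loop $m(\cdot,x_\perp)$ stays in the northern hemisphere. Away from the south pole, $\alpha-\alpha_\delta$ is a primitive of the form $(1-h')\,d\alpha$, whose total mass is $4\pi$. Stokes' formula, on the product of $\R$ with a half-line issued from $x_\perp$, shows that
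$$w_1(x_\perp)=\int_\R(\alpha-\alpha_\delta)(\partial_1m)\,dx_1\quad\text{modulo}\ 4\pi .$$
This integral is at most $\ell$ in absolute value, and \eqref{estw1} follows.

For $k\ge1$, let $A_k$ be the measure of $\{|w_1|>4\pi(k-\delta)\}$. The coarea formula and the isoperimetric inequality in the plane yield
$$4\pi(1-\delta)\sum_{k\ge1}\sqrt{4\pi A_k}\le\int_{\R^2}|\nabla w_1|\le(1+\delta)\int_U|\partial_1m||\nabla_\perp m|\le2(1+\delta)\sqrt{E_1^+E_\perp},$$
so that
$$4\pi\sum_{k\ge1}A_k\le\Big(\frac{1+\delta}{1-\delta}\Big)^2\frac{E_1^+E_\perp}{4\pi^2}.$$
On the other hand, we have the pointwise bound
$$|w_1|\le4\pi\sum_{k\ge1}1_{\{|w_1|>4\pi(k-\delta)\}}+\frac1\delta\dist(w_1,4\pi\Z).$$
Together with \eqref{estw0} and \eqref{estw1}, this gives \eqref{iso0}. Estimate \eqref{isodist} follows from \eqref{estw0} and \eqref{estw1} with $\delta=\frac14$, since $|U|\le KN$.
\end{proof}

We have $|U|\le K_\delta N$. By the Sobolev inequality $\|f\|_{L^6}^3\le K\prod_j\|\partial_jf\|_{L^2}$, we also have $|U|\le K_\delta E_1E_\perp^2$. Renaming $\delta$, we obtain

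\begin{cor}
\label{isocor}
For every $\delta>0$, there is a constant $K_\delta$ such that, on $\X$,
\begin{align}
\label{iso1}
|P|&\le(1+\delta)\sqrt{E_1N}+K_\delta E_1E_\perp,\\
\label{iso2}
|P|&\le(1+\delta)\frac{E_1E_\perp}{4\pi^2}+K_\delta\sqrt{E_1N}.
\end{align}
The same bounds hold for $\int|w|$.
\end{cor}

We say that a bounded sequence in $e+H^1$ \emph{vanishes} if all its translates converge weakly to $e$. In that case $\|m_n-e\|_{L^4}\to0$ by Lions' lemma \cite{Li}. The last term in \eqref{iso0} then tends to zero for each fixed $\delta$.

\subsection{Rotations of the target}

\begin{lemma}
\label{rotation}
Let $R:\R^3\to SO(3)$ be smooth and equal to the identity outside a compact set. Define the vector fields $A_j$ by $R^{-1}\partial_jR\,v=A_j\times v$. For $m\in\X$, we have
$$|\partial_j(Rm)|^2=|\partial_jm|^2+2A_j\cdot(m\times\partial_jm)+|A_j\times m|^2,\qquad P(Rm)=P(m)-\int_{\R^3}A_1\cdot m .$$
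In particular, for $F=E_1,E_\perp,N,P$, the difference $F(Rm)-F(m)$ is the restriction to $\X$ of a weakly sequentially continuous functional of $m\in e+H^1(\R^3)$, $|m|=1$.
\end{lemma}

\begin{proof}
We have $\partial_j(Rm)=R(\partial_jm+A_j\times m)$, which gives the first identity. It also gives
$$\det\big(Rm,\partial_j(Rm),\partial_1(Rm)\big)-\det(m,\partial_jm,\partial_1m)=A_j\cdot\partial_1m-A_1\cdot\partial_jm+m\cdot(A_j\times A_1).$$
Since $\partial_jA_1-\partial_1A_j+A_j\times A_1=0$, the right-hand side is equal to $\partial_1(A_j\cdot m)-\partial_j(A_1\cdot m)$. By \eqref{defw}, the function $w$ is therefore changed into $w-\int_\R A_1\cdot m\,dx_1$. The last assertion follows from Rellich's theorem.
\end{proof}

Given $\psi\in C_c^\infty(\R^3,\R^3)$, let $R_t$ be the exponential of $v\mapsto t\psi\times v$. Lemma \ref{rotation} gives
\begin{equation}
\label{variation}
F(R_tm)=F(m)+t\,dF(m)[\psi]+O(t^2),
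\end{equation}
uniformly on bounded sets of $e+H^1$, where
\begin{gather*}
dE_1(m)[\psi]=\int\partial_1\psi\cdot(m\times\partial_1m),\qquad dE_\perp(m)[\psi]=\int\nabla_\perp\psi\cdot(m\times\nabla_\perp m),\\
dN(m)[\psi]=-\int\psi\cdot(m\times e),\qquad dP(m)[\psi]=\int\psi\cdot\partial_1m .
\end{gather*}
These expressions make sense on $e+H^1$ and are weakly continuous there. A map $m$ is a weak solution if and only if $dS(m)=0$.

Rotations also allow us to remove a smooth weak limit from a sequence.

\begin{lemma}
\label{splitting}
Let $(m_n)$ be a sequence in $\X$ which converges weakly in $e+H^1$ to a smooth map $m\in\X$. Assume that $F(m_n)$ converges for $F=E_1,E_\perp,N,P$, and set $F'=\lim F(m_n)-F(m)$. Then $E_1'$, $E_\perp'$, $N'$ are non-negative, and $(E_1',E_\perp',N',P')$ satisfies \eqref{iso1} and \eqref{iso2}.
\end{lemma}

\begin{proof}
For $v\in\S^2$ close to $e$, let $\mathfrak r(v)$ be the rotation of smallest angle which sends $v$ to $e$. Since $\R^3$ is contractible, there is a smooth map $R_0:\R^3\to SO(3)$ such that $R_0m=e$. Outside a large ball, $\mathfrak r(m)R_0^{-1}=\mathcal R_\theta$ for some smooth real function $\theta$, because this region is simply connected. Cutting off $\theta$, we may assume that $R_0=\mathfrak r(m)$ outside a larger ball.

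Let $\chi$ be a smooth cut-off function, equal to $1$ on the unit ball, and let $\Pi(v)=v/|v|$. For $L$ large, we set
$$R=R_0\ \text{for}\ |x|\le L,\qquad R=\mathfrak r\big(\Pi(e+\chi(x/L)(m-e))\big)\ \text{for}\ |x|\ge L .$$
Then $\|Rm-e\|_{H^1}\le K\|m-e\|_{H^1(\{|x|>L\})}$. In view of \eqref{iso1}, the four numbers $F(Rm)$ tend to $0$ as $L\to\infty$. By Lemma \ref{rotation}, $F(Rm_n)\to F'+F(Rm)$ as $n\to\infty$. We apply Corollary \ref{isocor} to $Rm_n$, and we let $n$ and then $L$ tend to infinity.
\end{proof}

\section{Properties of finite energy solutions}
\label{secsol}

\subsection{Regularity of axisymmetric solutions}

Testing the weak formulation against fields of the form $m\times\xi$, we see that a weak solution satisfies
\begin{equation}
\label{elliptic}
-\Delta m=|\nabla m|^2m+f,\qquad f=\omega(e-m_3m)-c\,m\times\partial_1m\in L^2(\R^3).
\end{equation}
We use the following $\eps$-regularity theorem, which is a special case of the main result of Sharp \cite{Sh} (see \cite{Ev,RS} for $f=0$).

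\emph{There is $\eps_0>0$ with the following property. Let $m\in H^1(B(0,1),\S^2)$ solve $-\Delta m=|\nabla m|^2m+f$ in the unit ball of $\R^3$, with $f\in L^2$. Assume that $E(m,B(y,\rho))\le\eps_0\rho$ for all balls $B(y,\rho)\subset B(0,1)$. Then $m$ is H\"older continuous on $B(0,\frac12)$, with a norm bounded in terms of $\|f\|_{L^2}$.}

It is classical that continuous weak solutions to \eqref{elliptic} are smooth, with local bounds which depend on their modulus of continuity, and that they are real-analytic (see e.g. \cite{Mo}).

\begin{lemma}
\label{regularity}
Let $m$ be an axisymmetric weak solution.\\
i) The map $m$ is smooth on $\{r>0\}$, and it tends to $e$ at infinity in $\{r\ge\eps\}$ for every $\eps>0$.\\
ii) Assume moreover that $\omega>c^2/4$, and that there are $K$ and $\rho_1>0$ such that
\begin{equation}
\label{morrey}
E(m,B(y,\rho))\le K\rho^{\frac32}
\end{equation}
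for all $y$ on the axis and all $\rho\le\rho_1$. Then $m\in\X$ is real-analytic, and $m-e$ decays exponentially.
\end{lemma}

\begin{proof}
Consider a ball $B(y,\rho)$ and set $r_0=|y_\perp|$. If $r_0\ge2\rho$, then by axisymmetry
\begin{equation}
\label{meridian}
\frac1\rho E(m,B(y,\rho))\le K\int_D|\nabla m|^2\,dx_1\,dr,
\end{equation}
where $D$ is the disc of center $(y_1,r_0)$ and radius $\rho$. The function $|\nabla m|^2$ is integrable for $dx_1dr$ on $\{r\ge\eps/2\}$. Hence the right-hand side tends to $0$ with $\rho$, uniformly for $r_0\ge\eps$. The $\eps$-regularity theorem shows that $m$ is uniformly continuous and smooth on each set $\{r\ge\eps\}$. Since $m-e\in L^2$, statement i) follows.

Assume now \eqref{morrey}, and let $\eps$ be small. If $2\rho\le r_0\le\eps$, the right-hand side of \eqref{meridian} is at most
$$\frac K{r_0}E\big(m,B((y_1,0),2r_0)\big)\le K\sqrt\eps .$$
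If $r_0\le2\rho$, then $B(y,\rho)\subset B((y_1,0),3\rho)$, and the left-hand side of \eqref{meridian} is at most $K\sqrt\rho$. Hence $\rho^{-1}E(m,B(y,\rho))\to0$ as $\rho\to0$, uniformly on $\R^3$. It follows that $m$ is real-analytic with bounded derivatives, and that $m-e$ and $\nabla m$ tend to $0$ at infinity.

Finally, by \eqref{elliptic}, the function $v=(m_1+im_2)\exp(-icx_1/2)$ satisfies
$$-\Delta v+\Big(\omega-\frac{c^2}4\Big)v=o\big(|v|+|\nabla v|\big)\quad\text{as}\ |x|\to\infty .$$
Therefore $\Delta|v|^2\ge(\omega-c^2/4)|v|^2$ outside a ball, and the maximum principle gives the exponential decay.
\end{proof}

\subsection{Pohozaev identities}

\begin{lemma}
\label{poho}
i) If $m\in\X$ solves \eqref{TW}, then
\begin{equation}
\label{pohoid}
E_1=E_\perp+\omega N,\qquad E_1+\omega N=cP .
\end{equation}
ii) If $m$ is an axisymmetric weak solution, then there are axisymmetric maps $m_n\in\X$ such that $m_n\to m$ strongly in $e+H^1$ and $B(m_n)\to0$.
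\end{lemma}

\begin{proof}
Let $V$ be a smooth vector field, compactly supported in a region where $m$ is smooth. Multiplying \eqref{elliptic} by $V\cdot\nabla m$, we obtain
\begin{equation}
\label{inner}
\int\Big(\big(\tfrac12|\nabla m|^2+\omega\eta\big)\div V-\sum_{j,k}\partial_jV_k\,\partial_jm\cdot\partial_km+c\det(m,V\cdot\nabla m,\partial_1m)\Big)=0 .
\end{equation}
Let $\chi$ be a cut-off function on $\R$, equal to $1$ near $0$. For $m\in\X$, the choice $V=\chi(|x|/L)(x_1,0)$ gives the first identity in \eqref{pohoid} as $L\to\infty$.

Next we take $V=\chi(x_1/L')\zeta(r)(0,x_\perp)$, where $\zeta$ has compact support, and we let $L'\to\infty$. By \eqref{defw}, the last term in \eqref{inner} tends to $-c\int\div(\zeta x_\perp)\,w$. Hence,
\begin{equation}
\label{inner2}
\bigg|\int_{\R^3}\zeta\big(\tfrac12|\partial_1m|^2+\omega\eta\big)-c\int_{\R^2}\zeta w\bigg|\le K\int_{\R^3}r|\zeta'|\big(|\nabla m|^2+\eta\big)+K\int_{\R^2}r|\zeta'||w| .
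\end{equation}
The choice $\zeta=\chi(r/L)$ gives the second identity in \eqref{pohoid}.

We turn to ii). Since $m-e\in H^1(\R^3)$, there is a sequence $r_n\to0$ such that $r_n^2\|m(\cdot,r_n)-e\|_{H^1(\R)}^2\to0$. We set
$$m_n(x_1,r)=m(x_1,\max\{r,r_n\}).$$
By Lemma \ref{regularity} i), these maps belong to $\X$, and they converge strongly to $m$. By locality, there is a function $w$ on $(0,\infty)$ such that the function associated with $m_n$ is $w(\max\{r,r_n\})$. Corollary \ref{isocor} shows that $w\in L^1(\R^2)$, whereas \eqref{defw} gives $r|w(r)|\le\int_r^\infty s|w'(s)|\,ds\le E(m)$. Hence $P(m_n)\to\int_{\R^2}w$.

Inequality \eqref{inner2} holds for $m$ when $\zeta$ vanishes near $0$. We take $\zeta=\chi(r/L)(1-\chi(r/\eps))$, and we let $L\to\infty$ and $\eps\to0$. This yields $E_1(m)+\omega N(m)=c\int w$, that is $B(m_n)\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{smooth}}

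\setcounter{step}{0}
\begin{step}
The map $m$ is a weak solution.
\end{step}

Let $\psi$ be axisymmetric. We apply \eqref{almost} to $m'=R_tm_n$, with $a$ and $b$ equal to the exact increments of $E_1$ and $E_\perp$. By \eqref{variation}, we obtain $t\,dS(m)[\psi]\ge-Kt^2$ for small $t$ in the limit $n\to\infty$. Hence $dS(m)[\psi]=0$. Since $m$ is axisymmetric, $dS(m)[\psi]$ is unchanged when $\psi$ is replaced by its average over the rotations of $x_\perp$. Therefore $dS(m)=0$.

\begin{step}
\label{stepext}
Let $y$ be a point of the axis, $\mathcal B=B(y,\rho)$ and $G(\rho)=E(m_n,\mathcal B)$. For almost every $\rho$, there is an axisymmetric map $m'\in\X$, equal to $m_n$ outside $\mathcal B$, such that
$$E(m',\mathcal B)\le\frac\rho2G'(\rho).$$
\end{step}

On $\partial\mathcal B$, the map $m_n$ is a Lipschitz function $\gamma(\vartheta)$ of the polar angle $\vartheta\in[0,\pi]$. We write $\gamma=\Gamma\circ s$, where $s(\vartheta)=\int_0^\vartheta|\gamma'|$ and $\Gamma:[0,s(\pi)]\to\S^2$ is $1$-Lipschitz. Let $\bar s$ be the mean value of $s$ on $\partial\mathcal B$. In $\mathcal B$, we set
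$$m'=\Gamma\circ\tilde s,\qquad\tilde s=\bar s+\frac{|x-y|}\rho(s-\bar s).$$
The first non-zero eigenvalue of the unit sphere is $2$. Denoting by $\nabla_\top$ the tangential gradient, we obtain
$$\int_{\mathcal B}|\nabla m'|^2\le\int_{\mathcal B}|\nabla\tilde s|^2=\frac\rho3\int_{\partial\mathcal B}\Big(\frac{(s-\bar s)^2}{\rho^2}+|\nabla_\top s|^2\Big)\le\frac\rho2\int_{\partial\mathcal B}|\nabla_\top s|^2 .$$
This is the claim, because $|\nabla_\top s|=|\nabla_\top m_n|$.

\begin{step}
There are $\kappa>0$, $\rho_0>0$ and $K$, independent of $y$ and $n$, such that for almost every $\rho\le\rho_0$,
\begin{equation}
\label{ode}
g\equiv\min\{G(\rho),\kappa\}\le\frac23\rho G'(\rho)+K\rho^3+2\eps_n .
\end{equation}
\end{step}

Let $M\ge1$ be a bound for $E(m_n)$, and let $\kappa\le1$. We may assume that $\frac23\rho G'(\rho)<g$. The map $m'$ of Step \ref{stepext} then satisfies $E(m',\mathcal B)\le\frac34g$. We apply \eqref{almost} with
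$$a=E_1(m',\mathcal B)-\frac g{G(\rho)}E_1(m_n,\mathcal B),\qquad b=E_\perp(m',\mathcal B)-\frac g{G(\rho)}E_\perp(m_n,\mathcal B),$$
which is allowed since $g\le G(\rho)$. We have $a+b=E(m',\mathcal B)-g$, $|a|+|b|\le2g$ and $|\delta N|\le K\rho^3$. By \eqref{localP}, we also have $|\delta P|\le\rho G(\rho)\le M\rho g/\kappa$. If $\kappa$, and then $\rho_0$, are small enough, it follows that $d\le3g+K\rho^3\le d_0$, and that
$$g-E(m',\mathcal B)\le K\rho^3+\frac{cM\rho}\kappa g+Kd^2+\eps_n\le\frac g4+K\rho^3+\eps_n .$$
Inequality \eqref{ode} follows from Step \ref{stepext}.

\begin{step}
Proof of Proposition \ref{smooth} completed.
\end{step}

Decreasing $\rho_0$, we may assume that $K\rho_0^3+2\eps_n\le\kappa/3$ for $n$ large. Fix $\rho_1<\rho_0$ such that $\kappa\ln(\rho_0/\rho_1)>M$. If $G(\rho_1)\ge\kappa$, then \eqref{ode} gives $\rho G'\ge\kappa$ on $(\rho_1,\rho_0)$, so that $G(\rho_0)>M$. This is absurd. Hence $g=G$ on $(0,\rho_1)$, and \eqref{ode} may be written as
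$$\frac d{d\rho}\Big(\rho^{-\frac32}\big(G-2\eps_n\big)\Big)\ge-K\sqrt\rho .$$
Integrating up to $\rho_1$, we obtain $G(\rho)\le K\rho^{\frac32}+2\eps_n$ for $\rho\le\rho_1$. By lower semi-continuity, $m$ satisfies \eqref{morrey}, and Lemma \ref{regularity} ii) applies. \qed

\section{Properties of the minimization problem}
\label{secmin}

In this section, $c=1$ and $\frac14<\omega<\frac12$.

\subsection{Proof of Proposition \ref{level}}

Let $m\in\X\setminus\{e\}$ satisfy $B(m)\le0$. Choose $\delta$ such that $1+\delta<2\sqrt\omega$. By \eqref{iso1},
$$E_1+\omega N\le P\le\frac{1+\delta}{2\sqrt\omega}(E_1+\omega N)+K_\delta E_1E_\perp .$$
Hence $E_\perp$ is bounded below by a positive constant, and $\sigma>0$.

For the upper bounds, we open a core of size $\rho$ in the singular ring. Let $z=x_1+i(r-1)$, and let $\chi$ be a smooth cut-off function, with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. We set
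$$m_\rho=\frac{(2\,{\rm Re}\,\zeta,\ 2\,{\rm Im}\,\zeta,\ 1-|\zeta|^2)}{1+|\zeta|^2},\qquad\zeta=\frac{\rho\,\chi(|z|)}z .$$
The densities $\frac12|\nabla m_\rho|^2$, $\eta$ and $q=\det(m_\rho,\partial_1m_\rho,\partial_rm_\rho)$ depend only on $|z|$. They are $O(\rho^2)$ for $|z|\ge\frac14$, whereas for $|z|\le\frac14$,
$$\frac12|\nabla m_\rho|^2=q=\frac{4\rho^2}{(\rho^2+|z|^2)^2},\qquad\eta=\frac{2\rho^2}{\rho^2+|z|^2}.$$
Set $\mu=\rho^2|\ln\rho|$. Integrating with respect to $dx_1dr$, we find, up to errors $O(\rho^2)$,
$$\int\frac12|\nabla m_\rho|^2=\int q=4\pi,\qquad\int(r-1)^2q=\int\eta=4\pi\mu .$$
By \eqref{defw}, we have $w'=-\int q\,dx_1$, so that $P=\pi\int r^2q\,dx_1dr$. The terms which are odd in $r-1$ do not contribute to the integrals, and $E_1=E_\perp$ by symmetry. Therefore, up to errors $O(\rho^2)=o(\mu)$,
\begin{equation}
\label{expansion}
E_1(m_\rho)=E_\perp(m_\rho)=4\pi^2,\qquad N(m_\rho)=8\pi^2\mu,\qquad P(m_\rho)=4\pi^2(1+\mu).
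\end{equation}

Fix $0<k<1-2\omega$, and apply the dilation of parameters $(1-k\mu,1)$. By \eqref{dilation}, the resulting map satisfies
$$E_\perp=4\pi^2(1-k\mu)+o(\mu),\qquad B=4\pi^2(k+2\omega-1)\mu+o(\mu).$$
For $\rho$ small, we conclude that $\sigma<4\pi^2$.

Finally, apply to $m_\rho$ the isotropic dilation which makes $P$ equal to $4\pi^2$. Its ratio is $1-\frac\mu2+o(\mu)$. The resulting map satisfies $N\le\nu$ for $\rho$ small, and
$$E+\frac38N=8\pi^2\Big(1-\frac\mu2+\frac{3\mu}8\Big)+o(\mu)<8\pi^2 .$$
\qed

\subsection{The equation for weak limits}

We first check that the constraint is not degenerate.

\begin{lemma}
\label{nondeg}
Let $m\in e+H^1(\R^3)$ be a non-constant map with values in $\S^2$. Then $dB(m)\ne0$.
\end{lemma}

\begin{proof}
Assume that $dB(m)=0$. For almost every $x_\perp$, the map $\gamma=m(\cdot,x_\perp)\in e+H^1(\R)$ solves $\gamma\times(\gamma''+\omega e)+\gamma'=0$. This equation has the first integrals $|\gamma'|^2=2\omega\eta$ and $(\gamma\times\gamma')\cdot e=\eta$, from which
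$$(\eta')^2=\eta(2-\eta)|\gamma'|^2-\big((\gamma\times\gamma')\cdot e\big)^2=\eta^2(4\omega-1-2\omega\eta).$$
If $\gamma$ is not constant, the maximum of $\eta$ is therefore $(4\omega-1)/(2\omega)$. Since $|\eta'|\le2\sqrt\omega$, we obtain $\int_\R\eta\ge a$ for some $a=a(\omega)>0$. The function $x_\perp\mapsto\int_\R\eta\,dx_1$ thus belongs to $W^{1,1}(\R^2)$ and takes no value in $(0,a)$. It must vanish identically, which is a contradiction.
\end{proof}

In the sequel, we pass to subsequences so that $E_1$, $E_\perp$, $N$ and $P$ converge, and we denote their limits with a bar.

\begin{lemma}
\label{limit}
Let $(m_n)$ be a sequence in $\X$ which converges weakly in $e+H^1$ to a non-constant map $m$. Assume that $\bar E_\perp\le\sigma$ and $\bar B\le0$. Then $\bar E_\perp=\sigma$ and $\bar B=0$. Moreover, the number $D=\bar E_1-\omega\bar N$ is positive, and
\begin{equation}
\label{lagrange}
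D\,dE_\perp(m)+\sigma\,dB(m)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Given $\psi$, we apply to $m_n$ the rotation $R_t$, and then the dilation of parameters $(1+s,1)$. By \eqref{dilation} and \eqref{variation}, the limits of $E_\perp$ and $B$ along the new sequence are
$$\bar E_\perp+t\,dE_\perp(m)[\psi]+s\bar E_\perp+O(t^2+s^2)\quad\text{and}\quad\bar B+t\,dB(m)[\psi]-sD+O(t^2+s^2).$$
By definition of $\sigma$, we cannot have both the first one less than $\sigma$ and the second one negative.

Taking $s=0$ and $\psi$ such that $dB(m)[\psi]\ne0$, as we may by Lemma \ref{nondeg}, we deduce that $\bar E_\perp=\sigma$. Taking $t=0$ and $s<0$, we deduce that $\bar B=0$ and $D\ge0$. For every $\psi$, the linear map
$$(t,s)\mapsto\big(t\,dE_\perp(m)[\psi]+s\sigma,\ t\,dB(m)[\psi]-sD\big)$$
then misses the open negative quadrant. Its determinant vanishes, which is \eqref{lagrange}. Finally, $D\ne0$ by Lemma \ref{nondeg}.
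\end{proof}

After the dilation of parameters $(1,\sigma/D)$, we have $D=\sigma$, and \eqref{lagrange} means that $m$ is a weak solution.

We also need to cut a map along a plane on which it has little energy. The following extension is obtained by the mollification argument of Schoen and Uhlenbeck \cite{SU}.

\begin{lemma}
\label{cap}
Let $\gamma:\R^2\to\S^2$ be locally Lipschitz and tend to $e$ at infinity. If $\eps=\|\gamma-e\|_{H^1(\R^2)}$ is small enough, there is $v\in\X$ such that $v(x_1,0,x_3)=\gamma(x_1,x_3)$ and $\|v-e\|_{H^1(\R^3)}\le K\eps$.
\end{lemma}

\begin{proof}
Let $\gamma_s$ be a mollification of $\gamma$ at scale $s\in(0,1]$. The Poincar\'e inequality in dimension two gives $\dist(\gamma_s,\S^2)\le K\eps$, and we have $|\gamma_s-e|\le K\eps$ for $s\ge\frac12$. Moreover, $\gamma_s-e$, $\nabla\gamma_s$ and $\partial_s\gamma_s$ are bounded by $K\eps$ in $L^2(\R^2)$. We take $v=\Pi\big(e+\chi(|x_2|)(\gamma_{|x_2|}-e)\big)$, where $\Pi(v)=v/|v|$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$.
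\end{proof}

\subsection{Proof of Proposition \ref{weaksol}}

\setcounter{step}{0}
\begin{step}
There is a minimizing sequence $(m_n)$ for \eqref{defsigma} which is even in $x_2$ and in $x_3$, and such that $E_1(m_n)+\omega N(m_n)=1$.
\end{step}

Let $m$ be admissible for \eqref{defsigma}, so that $E_\perp(m)>0$. We choose a line $\{x_2=a\}$ in $\R^2$ whose two sides $H$ and $H'$ satisfy $E_\perp(m^H)=E_\perp(m^{H'})=E_\perp(m)$. By \eqref{double}, one of these two maps satisfies $B\le0$. We repeat this operation in the variable $x_3$, and we translate. The normalization is obtained by a dilation of parameters $(1,\tau)$, which changes neither $E_\perp$ nor the sign of $B$.

\begin{step}
The sequence $(m_n)$ does not vanish.
\end{step}

By Proposition \ref{level}, the number $\theta=\max\big\{\frac1{2\sqrt\omega},\frac\sigma{4\pi^2}\big\}$ is less than $1$. If the sequence vanishes, then \eqref{iso0} gives
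$$1\le P(m_n)\le(1+K\delta)\,\theta\,\big(E_1^-+\omega N+E_1^+\big)+o(1)=(1+K\delta)\,\theta+o(1).$$
This is impossible for $\delta$ small. Hence, up to a subsequence, there are points $y_n$ such that $m_n(\cdot+y_n)$ converges weakly to a non-constant map $v$.

\begin{step}
The points $y_n$ remain at bounded distance from the axis.
\end{step}

Otherwise, we may assume by symmetry that their second coordinate $a_n$ tends to $+\infty$. By averaging, there are numbers $b_n\in(a_n/4,a_n/2)$ such that the trace of $m_n-e$ on the plane $\{x_2=b_n\}$ tends to $0$ in $H^1(\R^2)$. Let $m_n^+$ be equal to $m_n$ on $\{x_2>b_n\}$, and let $m_n^0$ be equal to $m_n$ on $\{|x_2|<b_n\}$. On the remaining half-spaces, we define these maps by the extension of Lemma \ref{cap}. By the locality of $w$, Corollary \ref{isocor} and the evenness of $m_n$,
$$F(m_n)=2F(m_n^+)+F(m_n^0)+o(1)\qquad\text{for}\ F=E_\perp,\ B .$$
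The maps $m_n^+(\cdot+y_n)$ converge weakly to $v$, and $E_\perp(v)>0$. Hence $E_\perp(m_n^0)<\sigma$ for $n$ large, which forces $B(m_n^0)\ge0$. It follows that
$$\limsup B(m_n^+)\le0,\qquad\limsup E_\perp(m_n^+)\le\frac\sigma2 .$$
This contradicts Lemma \ref{limit}.

\begin{step}
Proof of Proposition \ref{weaksol} completed.
\end{step}

After translations in $x_1$, we may now assume that $m_n$ converges weakly to a non-constant map $m$, with $E_\perp(m)\le\sigma$. After a fixed dilation, we may also assume that $D=\sigma$ in Lemma \ref{limit}, so that $m$ is a weak solution. It remains to prove that $m$ is axisymmetric.

Let $(r,\vartheta)$ be polar coordinates for $x_\perp$, and let $H$ be the half-plane $\{\beta<\vartheta<\beta+\pi\}$. The maps $m_n$ are invariant under $x_\perp\mapsto-x_\perp$. Hence $m_n^H$ has the same values of $E_1$, $E_\perp$, $N$ and $P$ as $m_n$, and it converges weakly to the non-constant map $m^H$. By Lemma \ref{limit}, $m^H$ is also a weak solution, with the same parameters. We test its equation against the even extension of $\psi\in C_c^\infty(\R^3,\R^3)$ from $\R\times H$. This yields
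$$\int_{\R\times H}\mathcal L(\psi)=0,\qquad\text{where}\quad\mathcal L(\psi)=\sum_j\partial_j\psi\cdot(m\times\partial_jm)-\psi\cdot(\omega\,m\times e+\partial_1m).$$
Let $\psi$ be supported in a sector $\{r>0,\ \beta_1<\vartheta<\beta_2\}$, with $\beta_2-\beta_1<\pi$. Integrating the last identity over $\beta\in(\beta_1,\beta_2)$, we obtain $\int(\vartheta-\beta_1)\mathcal L(\psi)=0$. Since $m$ is a weak solution, we also have $\int\mathcal L((\vartheta-\beta_1)\psi)=0$. The difference of these two identities is
$$\int_{\R^3}\frac1{r^2}\,\psi\cdot(m\times\partial_\vartheta m)=0 .$$
Therefore $m\times\partial_\vartheta m=0$. As $\partial_\vartheta m$ is orthogonal to $m$, it vanishes. \qed

\section{Proof of the main theorems}
\label{secproofs}

\subsection{Proof of Theorem \ref{main}}

We may assume that $c=1$. Let $m$ be the weak solution given by Proposition \ref{weaksol}, and let $(m_n)$ now denote its axisymmetric approximation from Lemma \ref{poho} ii). Lemma \ref{limit} applies to this sequence. It gives $E_\perp(m)=\sigma$, as well as \eqref{lagrange} with $D=E_1(m)-\omega N(m)$. Since $dE_\perp(m)+dB(m)=0$ and $dB(m)\ne0$, we have $D=\sigma$.

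We claim that $(m_n)$ is almost minimizing for $(1,\omega)$. Let $m'$, $a$, $b$ and $d$ be as in \eqref{almost}, with $d$ small, and apply to $m'$ the dilation of parameters $(1+s,1)$. The value of $B$ for the resulting map is at most
$$\frac{E_1(m_n)+a}{1+s}+(1+s)\,\omega N(m')-P(m')=a+\omega\,\delta N-\delta P-\sigma s+O(d^2+s^2)+o(1),$$
where $o(1)$ tends to $0$ as $n\to\infty$, uniformly with respect to $m'$ and $s$. It is negative for
$$s=\frac{a+\omega\,\delta N-\delta P}\sigma+Kd^2+\eps_n,$$
if $K$ is large and $\eps_n$ tends to $0$ slowly enough. The definition of $\sigma$ then gives $\sigma\le(1+s)(E_\perp(m_n)+b)$. Expanding this inequality yields \eqref{almost}.

By Proposition \ref{smooth}, $m$ is a real-analytic and exponentially localized solution in $\X$. By Lemma \ref{poho} i), $B(m)=0$, so that $m$ achieves \eqref{defsigma} and $S(m)=\sigma$. The bounds on $\sigma$ come from Proposition \ref{level}. Finally, any non-constant solution in $\X$ satisfies $B=0$, so that its action is equal to $E_\perp\ge\sigma$. \qed

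\subsection{Proof of Theorem \ref{symmetry}}

Lemma \ref{limit}, applied to a constant sequence, shows that any minimizer $m$ satisfies $B(m)=0$ and solves \eqref{TW} after a dilation of $x_\perp$. Being continuous, it is real-analytic.

We now argue as in \cite{Lo,BGS}. Consider a line in $\R^2$ whose two sides satisfy $E_\perp(m^H)=E_\perp(m^{H'})=\sigma$. By \eqref{double}, one of these two maps satisfies $B\le0$. It is a minimizer, hence it is real-analytic. Since it coincides with $m$ on a half-space, it is equal to $m$. Thus $m$ is symmetric with respect to the line.

There is such a line in each direction, so that after a translation $m$ is even in $x_2$ and in $x_3$. Every line through the origin then divides $E_\perp$ into equal parts, and $m$ is axisymmetric. \qed

\subsection{Proof of Theorem \ref{rings}}

We set $p=4\pi^2$ and $\omega_0=\frac38$. Let $(m_n)$ be a minimizing sequence for \eqref{defI}. In Steps 1 to 3, $o_\nu(1)$ denotes a quantity which tends to $0$ with $\nu$, uniformly with respect to the sequence. By Proposition \ref{level} and \eqref{iso2}, we have
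$$\bar E_1+\bar E_\perp<8\pi^2,\qquad\bar E_1\bar E_\perp\ge16\pi^4-o_\nu(1).$$
Therefore,
\begin{equation}
\label{equi}
\bar E_1=4\pi^2+o_\nu(1),\qquad\bar E_\perp=4\pi^2+o_\nu(1).
\end{equation}

\setcounter{step}{0}
\begin{step}
For $\nu$ small, the sequence $(m_n)$ does not vanish.
\end{step}

Assume the contrary, and consider the quantity $E_1^-+\omega_0N$ in \eqref{iso0}. Let $\xi\in[0,I(\nu)]$ be one of its limit points as $n\to\infty$ and then $\delta\to0$. We use the bounds
$$\sqrt{E_1^-N}\le\min\Big\{\frac{E_1^-+\omega_0N}{2\sqrt{\omega_0}},\ \sqrt{E_1\nu}\Big\},\qquad E_1^+E_\perp\le\frac14(E_1^++E_\perp)^2 .$$
They give
$$4\pi^2\le\min\Big\{\frac\xi{2\sqrt{\omega_0}},\ \sqrt{8\pi^2\nu}\Big\}+\frac{(I(\nu)-\xi)^2}{16\pi^2}.$$
Since $I(\nu)<8\pi^2$, it follows that
$$\xi\Big(1-\frac\xi{16\pi^2}\Big)<\min\Big\{\frac\xi{2\sqrt{\omega_0}},\ \sqrt{8\pi^2\nu}\Big\}.$$
The second bound shows that $\xi=o_\nu(1)$. The first one is then impossible for $\nu$ small, because $2\sqrt{\omega_0}>1$.

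Hence some translates of $m_n$ have a non-constant weak limit. The translations stay at bounded distance from the axis: otherwise, by axisymmetry, arbitrarily many disjoint balls would each carry a fixed amount of energy. After translations in $x_1$, we may thus assume that $m_n\rightharpoonup m\ne e$. In particular, $\bar N>0$.

\begin{step}
The sequence $(m_n)$ is almost minimizing for the numbers $(c,\omega)$ defined by
\begin{equation}
\label{multipliers}
\bar E_1=\bar E_\perp+\omega\bar N,\qquad\bar E_1+\omega\bar N=cp .
\end{equation}
Moreover, $\omega\ge\omega_0$ and $c=1+o_\nu(1)$.
\end{step}

Let $m'$, $a$, $b$ and $d$ be as in \eqref{almost}, with $d$ small. We apply to $m'$ the dilation of parameters
$$\tau=\frac p{P(m')},\qquad\lambda=\frac{N(m_n)}{\tau N(m')}.$$
The resulting map has the same values of $N$ and $P$ as $m_n$. Hence,
$$\frac\tau\lambda\big(E_1(m_n)+a\big)+\lambda\big(E_\perp(m_n)+b\big)\ge E(m_n)-o(1).$$
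Expanding this inequality gives
$$a+b+\frac{\bar E_1-\bar E_\perp}{\bar N}\,\delta N-\frac{2\bar E_1-\bar E_\perp}p\,\delta P\ge-Kd^2-o(1),$$
which is \eqref{almost}.

Next, the dilations of parameters $(\lambda,1)$ with $\lambda<1$ preserve the constraints. The function $\lambda\mapsto\bar E_1/\lambda+\lambda(\bar E_\perp+\omega_0\bar N)$ therefore has a non-positive derivative at $\lambda=1$, which means that $\omega\ge\omega_0$. Finally, $c=(2\bar E_1-\bar E_\perp)/p=1+o_\nu(1)$ by \eqref{equi}.

\begin{step}
Proof of statement i).
\end{step}

For $\nu$ small, we have $c\le\frac{11}{10}<2\sqrt{\omega_0}$. By Proposition \ref{smooth}, $m$ is a real-analytic and exponentially localized solution in $\X$. Let $(E_1',E_\perp',N',P')$ be as in Lemma \ref{splitting}. Let $(E_1,E_\perp,N,P)$ denote either this quadruple or the one associated with $m$. In both cases, \eqref{iso1} and \eqref{iso2} hold, and $N\le\nu$. By Lemma \ref{poho} and \eqref{multipliers}, identities \eqref{pohoid} hold in both cases as well.

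We claim that
\begin{equation}
\label{gap}
E_1>0\quad\Longrightarrow\quad E_\perp\ge4\pi^2-o_\nu(1).
\end{equation}
Indeed, \eqref{iso1} gives
$$E_1+\omega N=cP\le\frac{11(1+\delta)}{20\sqrt{\omega_0}}(E_1+\omega N)+K_\delta E_1E_\perp .$$
For $\delta$ small, we deduce that $E_\perp\ge\kappa_0$, where $\kappa_0>0$ is universal. Hence $E_1\ge E_\perp\ge\kappa_0$. Dividing the inequality $E_1\le cP$ by $E_1$ and using \eqref{iso2}, we obtain
$$1\le c(1+\delta)\frac{E_\perp}{4\pi^2}+K_\delta\sqrt{\frac\nu{\kappa_0}}$$
for every $\delta>0$. This proves \eqref{gap}.

We have $E_1(m)>0$ and $E_\perp(m)+E_\perp'=4\pi^2+o_\nu(1)$. For $\nu$ small, \eqref{gap} therefore forces $E_1'=0$. By \eqref{pohoid}, we then have $E_\perp'=N'=P'=0$. Thus $m_n\to m$ strongly in $e+H^1$, and $m\in\M_\nu$. The same argument, applied to a constant sequence, shows that every element of $\M_\nu$ has the stated properties.

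\begin{step}
Proof of statement ii).
\end{step}

The solutions under consideration take their values in $\X$, and they conserve $E$, $N$ and $P$. Assume by contradiction that there are such solutions $u_n$, and times $t_n$, with
$$\dist_{H^1}(u_n(0),\M_\nu)\to0,\qquad\dist_{H^1}(u_n(t_n),\M_\nu)\ge\eps .$$
By i), we may assume that $u_n(0)\to m\in\M_\nu$ in $e+H^1$. Lemma \ref{splitting} then gives $P(u_n(0))\to p$. Hence the values of $E$, $N$ and $P$ at $u_n(t_n)$ converge to those at $m$. After dilations whose parameters tend to $(1,1)$, the maps $u_n(t_n)$ form a minimizing sequence for \eqref{defI}. By i), a subsequence converges to an element of $\M_\nu$ up to translations in $x_1$. This is a contradiction.

\begin{step}
Proof of statement iii).
\end{step}

The convergence of the speeds was proved in Step 2. Let $w_n$ be the function associated with $m_n$. By \eqref{defw}, we have $\int_{\R^2}|\nabla w_n|\le E(m_n)<8\pi^2$. Since $w_n$ is radial, this gives $|w_n(r)|\le4\pi/r$, so that $|w_n|=\dist(w_n,4\pi\Z)$ for $r\ge2$. In view of \eqref{isodist}, a subsequence of $(w_n)$ converges in $L^1(\R^2)$ to a radial function $w_\infty$ with values in $4\pi\Z$. Its integral is $4\pi^2$, and its total variation is at most $8\pi^2$.

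If $w_\infty$ drops by $4\pi k_i$ at the radii $r_i$, this reads as
$$\sum_ik_ir_i^2=1,\qquad\sum_i|k_i|r_i\le1 .$$
Hence there is only one jump, and $w_\infty=4\pi1_{\{r<1\}}$. Since $\frac12\int_\R|\nabla m_n|^2dx_1\ge|\nabla w_n|$, lower semi-continuity shows that $E(m_n)\to8\pi^2$, and that the energy of $m_n$ in $\{|r-1|\ge\eps\}$ tends to $0$ for every $\eps>0$.

By averaging, we can choose $r_n^-\in(\frac14,\frac12)$ and $r_n^+\in(\frac32,2)$ such that
$$\|m_n(\cdot,r_n^\pm)-e\|_{H^1(\R)}\to0,\qquad w_n(r_n^-)\to4\pi,\qquad w_n(r_n^+)\to0 .$$
We extend $m_n$ from the strip $\R\times(r_n^-,r_n^+)$ to $\R^2$, by linear interpolation with $e$ and projection on $\S^2$. The Dirichlet energies of these extensions tend to $4\pi$. By \eqref{defw}, their degree is $\frac1{4\pi}(w_n(r_n^-)-w_n(r_n^+))+o(1)$, hence it is equal to $1$ for $n$ large.

By the rigidity theorem of \cite{BMS}, any map $v:\R^2\to\S^2$ of finite energy and of degree one satisfies
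$$\inf_Q\int_{\R^2}|\nabla(v-Q)|^2\le K\Big(\int_{\R^2}|\nabla v|^2-8\pi\Big),$$
where $Q$ runs over the harmonic maps of degree one. This provides the maps $Q_n$. The energy density of $Q_n$ has the form $4\rho_n^2/(\rho_n^2+|z-z_n|^2)^2$, and it concentrates on the line $\{r=1\}$. Therefore $\rho_n\to0$, and the distance of $z_n$ to this line tends to $0$. After translations in $x_1$, the energy of $m_n$ concentrates on the circle $\{x_1=0,\ r=1\}$, with density $4\pi$. This completes the proof of Theorem \ref{rings}. \qed

\end{document}
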